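# Generalized Sorting with a Nearly Linear Number of Comparisons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the problem of sorting $n$ items when only certain pairs may be compared. The allowed pairs form an arbitrary known graph, and the only promise is that comparing all of them would determine the order. Huang, Kannan and Khanna showed in 2011 that $\tilde O(n^{3/2})$ comparisons suffice, and to our knowledge this exponent has not been improved. We give a randomized algorithm that never errs, runs in expected polynomial time, and makes $O(n\log^4 n)$ comparisons in expectation on every graph. This is optimal up to logarithmic factors. The algorithm first learns a prediction that is wrong on few edges, and then corrects it.

The learning step needs no promise beyond acyclicity. We show that on $n$-vertex graphs, the worst-case cost of orienting all but $w$ edges correctly is $\tilde\Theta(n+n^2/w)$ comparisons.

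## 1 Introduction

We study the *generalized sorting problem*, also known as sorting with forbidden comparisons. The input is a graph $G$ on $n$ vertices whose edges carry a hidden acyclic orientation. A query names an edge and reveals its direction, and pairs that are not edges cannot be queried. We look at two goals.

***(Exact Sorting)*** In the first, the orientation is promised to contain a directed Hamiltonian path, and we must find that path. When $G$ is complete, this is ordinary sorting. On a general graph the usual methods break down, because a pivot can be compared only with its neighbors. The central question is whether forbidding comparisons can make sorting polynomially harder. We show that it cannot.

***(Approximate Prediction)*** In the second, there is no promise, and we must predict the direction of every edge while making few errors. This is active learning of a ranking from a restricted pool of pairs. We determine the tradeoff between queries and errors up to logarithmic factors.

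Restricted comparisons arise in matching nuts to bolts, in ranking players of whom only some can meet, and in sorting with priced comparisons when each price is one or infinite.

Our starting point is an idea that Amin, Cummings, Dworkin, Kearns and Roth [2] used to predict the purchases of a consumer. Each purchase reveals pairwise comparisons between hidden values. Their learner keeps the polytope of values consistent with these comparisons and predicts with a random point of it. Its chance of a mistake is the fraction of volume it is about to lose, so a lower bound on the volume limits the number of mistakes.

That learner is shown its mistakes for free, whereas we must pay to find ours. If $w$ of the $m$ edges are mispredicted, random queries find one at cost $m/w$. The volume argument may need about $n\log n$ mistakes, for a total cost of about $(mn/w)\log n$. Balancing this against $w$ leads to the known bound $\tilde O(\sqrt{mn})$. We get past it by applying the volume argument a second time, in dimension only $\tilde O(n^2/m)$.

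### 1.1 Our Results

We begin with exact sorting. The argument has two steps, and the first assumes that a good prediction is already in hand. It applies to orientations of any *width*, where width one means that there is a Hamiltonian path.

**Theorem 1 (Informal).** *Given a prediction with $w$ wrong edges, an orientation of width at most $d$ can be determined with $O(w+nd\log n)$ queries.*

For $d=1$ this bound is due to Lu, Ren, Sun and Zhang [15]. We give a short proof for all $d$. The second step is the main contribution of the paper.

**Theorem 2 (Informal).** *For any graph and any acyclic orientation, $O(n\log^4 n)$ queries suffice to compute a prediction with $O(n\log n)$ wrong edges.*

The algorithm repeatedly halves the set of edges that are still in doubt. To do so safely, it must locate almost all the wrong edges of its current guess while querying very few of them. It samples a few wrong edges, queries the edges around them, and uses the answers to give every vertex a score. The remaining wrong edges then tend to point to vertices of unusually low score.

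Combining the two steps gives our first main result.

**Theorem 3 (Informal).** *Generalized sorting takes $O(n\log^4 n)$ queries on every graph. More generally, an orientation of width at most $d$ can be determined with $O(n\log^4 n+nd\log n)$ queries.*

Both bounds are optimal up to logarithmic factors. Our second main result says the same of the learning step.

**Theorem 4 (Informal).** *The worst-case number of queries needed to predict all but $w$ edges is $\tilde\Theta(n+n^2/w)$.*

### 1.2 Related Work

The closest earlier results are those of Huang, Kannan and Khanna [8] and of Kuszmaul and Narayanan [13]. The former gave an $\tilde O(n^{3/2})$ algorithm based on counting consistent orders. The latter obtained $\tilde O(\sqrt{mn})$ on graphs with $m$ edges, together with an optimal bound for random graphs. These are the best worst-case bounds known to us, and both are $\tilde O(n^{3/2})$ on dense graphs. For width $d$, Jiang, Wang, Zhang and Zhang [10] obtained $\tilde O(nd+n^{3/2})$, and Theorem 3 removes the second term. Our correction step follows Lu et al. [15] in making each vertex responsible for the edges predicted to enter it.

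Nearly linear bounds were known for special graphs, including the complete bipartite graphs of the nuts-and-bolts problem [1] and graphs that lack only $\tilde O(n)$ edges [3]. Priced comparisons were introduced by Charikar et al. [5].

The sampling rule of [2] is an efficient form of the halving algorithm [14]. Counting consistent orders has a long history in sorting [7, 11], and Oki and Sakaue [16] recently used a volume argument for inverse optimization. Our second use of volume is a form of Occam's razor [4]. The idea of trapping a sparse hidden set with the help of a few sampled vertices is inspired by the graph container method of Kleitman and Winston [12]. Two of our proofs use backwards analysis [17].

## 2 Preliminaries

Let $G=(V,E)$ be a simple graph on $n\ge2$ vertices, and put $L=\lceil 7\ln n\rceil$. The hidden orientation is acyclic and is fixed before the algorithm makes any random choice. Its *width* is the largest size of a set of vertices none of which can reach another. For the analysis we fix a topological order $<$ of the hidden orientation, and say that $u$ is *before* $v$ if $u<v$.

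A *prediction* assigns a direction to each edge in some set, and need not be acyclic. An edge predicted to go from $u$ to $v$ is an *arc* $(u,v)$ with *tail* $u$ and *head* $v$. The arc is *right* if $u<v$ and *wrong* otherwise.

Up to a null set, the cube $[0,1]^k$ is the union of $k!$ simplices of volume $1/k!$, one for each order of the coordinates. An acyclic system of constraints $z_i\le z_j$ defines a polytope made of some of these simplices. Our algorithms draw uniform points from such polytopes, but use only the order of the coordinates. That order is a uniformly random linear extension of the constraints, which can be sampled exactly in expected polynomial time [9]. This result is needed only for the running time.

We use one case of Hoeffding's inequality: a sum of $N$ independent Bernoulli variables, each with mean above $1/2$, is at most $N/4$ with probability at most $e^{-N/8}$.

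## 3 Sorting in the Exact Model

We first show how to recover the orientation from a prediction, and then how to learn a prediction with few errors.

### 3.1 Sorting from a Given Prediction

Each vertex examines the arcs that enter it in random order. It pauses whenever too little is known about the order among the in-neighbors it has confirmed.

> **Algorithm `Finish`$(\sigma,d)$**
>
> Each vertex $v$ lists the tails of the arcs of $\sigma$ entering $v$ in an independent, uniformly random order, and sets $S_v=\emptyset$.
>
> In round $r=1,2,\dots$, write $u\prec_r u'$ if the edges queried in earlier rounds contain a directed path from $u$ to $u'$. A vertex $v$ is *active* if its list is nonempty and $S_v$ has at most $d$ maximal elements under $\prec_r$. All active vertices $v$ simultaneously do the following.
>
> 1. Remove the next entry $u$ from the list.
> 2. If $u\prec_r s$ for some $s\in S_v$, declare $(u,v)$ right without a query.
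> 3. Otherwise query $(u,v)$, and add $u$ to $S_v$ if the arc is right.
>
> Stop when all lists are empty.

**Theorem 1.** *Let $\sigma$ be a prediction on $E$ with $w$ wrong arcs, and let the hidden orientation have width at most $d$. Algorithm `Finish` determines the direction of every edge in polynomial time. Its expected number of queries is at most $w+(d+1)n(1+\ln n)$.*

*Proof.* Every declaration in Step 2 is correct, since $u<s<v$. We need to prove termination and to count queries. For convenience, let idle rounds continue after the algorithm stops.

**Lemma 1.** *Let $U$ be the set of vertices before $v$. The restrictions of $\prec_1,\prec_2,\dots$ to $U$ depend only on the lists of the vertices in $U$. They eventually agree with true reachability on $U$, and $v$ eventually empties its list.*

*Proof.* A directed path that ends in $U$ lies inside $U$. An edge inside $U$ can be queried only by its predicted head, which is in $U$. The action of a vertex $x$ in round $r$ depends only on its list, the answers to its own queries, and the restriction of $\prec_r$ to the vertices before $x$. The first claim follows by induction on $r$.

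For the other claims, assume by induction along $<$ that every vertex of $U$ empties its list. Then every edge inside $U$ is either queried or implied by a path of queried edges. So $\prec_r$ eventually agrees with true reachability on $U$. From then on $S_v$ has at most $d$ maximal elements, and $v$ is active until its list is empty. ∎ (Lemma 1)

A round with no active vertex changes nothing. Lemma 1 therefore shows that the algorithm stops within $|E|$ rounds. Each wrong arc is queried once, so it remains to count the right arcs.

**Lemma 2.** *Each vertex $v$ queries at most $(d+1)(1+\ln n)$ right arcs in expectation.*

*Proof.* Condition on the lists of the vertices before $v$. By Lemma 1, this fixes every relation $\prec_r$ on those vertices. Let $u_1,u_2,\dots$ be the entries of $v$'s list that are before $v$. They appear in uniformly random order.

For a set $S$ of such entries, let $\tau(S)$ be the first round $r$ in which $S$ has at most $d$ maximal elements under $\prec_r$. This is finite by Lemma 1. Call $u\in S$ *exposed in $S$* if $u$ is maximal in $S$ in round $\tau(S\setminus\{u\})$.

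Suppose that $v$ queries $(u_i,v)$ in round $r$. Each of $u_1,\dots,u_{i-1}$ is in $S_v$ or lies below an element of $S_v$. Hence $\{u_1,\dots,u_{i-1}\}$ has the same maximal elements as $S_v$, and $r\ge\tau(\{u_1,\dots,u_{i-1}\})$. Since Step 2 did not apply, $u_i$ is maximal in $\{u_1,\dots,u_i\}$ in round $r$. The relations only grow, so $u_i$ was also maximal in all earlier rounds. Thus $u_i$ is exposed in $\{u_1,\dots,u_i\}$.

We claim that any set $S$ has at most $d+1$ exposed elements. Choose an exposed $u$ that minimizes $r_0=\tau(S\setminus\{u\})$. Every exposed element is maximal in $S$ in round $r_0$. Those other than $u$ are then maximal in $S\setminus\{u\}$, so there are at most $d$ of them.

Given the set $\{u_1,\dots,u_i\}$, the element $u_i$ is uniform in it. So $(u_i,v)$ is queried with probability at most $(d+1)/i$, and we sum over $i\le n$. ∎ (Lemma 2)

∎ (Theorem 1)

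### 3.2 Learning a Prediction

Algorithm `LearnOrient` keeps a set $F$ of undecided edges. In each stage it guesses their directions, sets aside a subset that contains nearly all the wrong guesses, and commits to the rest. It calls two subroutines, `Guess` and `Sieve`, which are given in the proof below.

> **Algorithm `LearnOrient`$(t)$**
>
> Set $F=E$, and run the following stage $L$ times.
>
> 1. Let $m=|F|$. If $m\le72nL$, query all of $F$, commit to the answers, and stop.
> 2. Let $h=\lfloor m/(8nL)\rfloor$ and $D=\lceil m/n\rceil$. Turn $F$ into a set of arcs by calling `Guess`$(F,\lceil72L^2\ln n!\rceil)$.
> 3. Split the arcs leaving each vertex into *bundles* of size $D$, with at most one smaller bundle per vertex.
> 4. Query each arc independently with probability $q=\min(1,L/h)$. Let $F'$ be the union of the bundles in which a wrong arc was seen, and let $A=F\setminus F'$.
> 5. Repeat $L$ times: call `Sieve`$(A,h,t)$, delete the returned arcs from $A$ and from their bundles, and add them to $F'$.
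> 6. Commit to the guessed directions on $A$. Replace $F$ by the edges of $F'$.
>
> Orient any edges left in $F$ arbitrarily.

**Theorem 2.** *For every graph, every acyclic orientation and every $t\ge1$, Algorithm `LearnOrient` outputs a prediction on $E$ with at most $4Lt$ wrong arcs in expectation. It runs in expected polynomial time, and its expected number of queries is*
$$O\!\left(n\log^4 n+\frac{n^2\log^4 n}{t}\right).$$

*Proof.* We analyze the two subroutines, then one stage, and finally the whole run. The first subroutine is the sampling rule of [2], applied to random edges.

> **Algorithm `Guess`$(F,N)$**
>
> 1. Choose $s$ uniformly from $\{0,\dots,N-1\}$, and query $s$ independent uniform edges of $F$.
> 2. Let $C_s$ be the set of $z\in[0,1]^V$ with $z_u\le z_v$ for every answer $u\to v$.
> 3. Draw $z$ uniformly from $C_s$. Direct each edge of $F$ toward the endpoint with the larger coordinate.

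**Lemma 3.** *The expected number of wrong arcs produced by `Guess` is at most $|F|\ln(n!)/N$.*

*Proof.* Imagine making all $N$ queries, which gives polytopes $C_0\supseteq\dots\supseteq C_N$. A uniform point of $C_s$ mispredicts edge number $s+1$ with probability
$$1-\frac{\operatorname{Vol}(C_{s+1})}{\operatorname{Vol}(C_s)}\le\ln\frac{\operatorname{Vol}(C_s)}{\operatorname{Vol}(C_{s+1})}.$$
The polytope $C_N$ contains the simplex of the order $<$. So these probabilities sum to at most $\ln n!$. Edge number $s+1$ is uniform in $F$ and independent of $C_s$. The expectation of the $s$th probability is therefore the expected fraction of $F$ mispredicted by a uniform point of $C_s$. Averaging over $s$ proves the lemma. ∎ (Lemma 3)

We now turn to the sieve. In a bundle with tail $u$, the wrong arcs are exactly those whose heads are before $u$. If we could sort each bundle by the positions of its heads, the wrong arcs would come first.

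We estimate the position of a vertex by the latest of $k$ *reference* tails known to be before it. The references are themselves tails of random wrong arcs. A further random tail would rarely be later than all the references that precede a given vertex, so the estimate is good exactly where we need it. We usually cannot compare the references with one another, so we draw their order from a polytope of consistent values.

> **Algorithm `Sieve`$(A,h,t)$**
>
> Let $k=\lceil32n/h\rceil$ and $K=k+4kL$.
>
> 1. Query $\lceil2K|A|/t\rceil$ independent uniform arcs of $A$. If fewer than $K$ draws are wrong, return $\emptyset$. Otherwise let $(u_1,v_1),\dots,(u_K,v_K)$ be the first $K$ wrong draws, with repetitions allowed. Let $b_i$ be the bundle containing $(u_i,v_i)$.
> 2. Query all arcs of $b_1,\dots,b_K$. Say that $i$ *covers* $v$ if $(u_i,v)$ is a right arc of $b_i$.
> 3. Draw $z$ uniformly from $\{z\in[0,1]^K: z_i\le z_j\text{ whenever }i\text{ covers }v_j\}$.
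> 4. Call $1,\dots,k$ the *references*. Give each vertex $v$ the score $\max\{z_i: i\le k,\ i\text{ covers }v\}$, or $0$ if no reference covers it.
> 5. From each bundle, return the $h$ arcs whose heads have the lowest scores, or the whole bundle if it is smaller. Break ties by a fixed numbering of $V$.

If $i$ covers $v_j$, then $u_i<v_j<u_j$. The constraints in Step 3 are therefore acyclic, and the coordinates of $z$ are almost surely positive and distinct.

**Lemma 4.** *Let $n\ge33$ and $1\le h\le n$, and let $W$ be the set of wrong arcs in $A$. Suppose that $|W|\ge t$ and that every bundle has at most $h/2$ wrong arcs. Then with probability at least $1/2$, `Sieve` returns at least half of $W$.*

*Proof.* The number of wrong draws in Step 1 has mean $\mu\ge2K$ and variance at most $\mu$. By Chebyshev's inequality, it is below $K$ with probability at most $4/\mu\le1/8$. Condition on the opposite event. The $K$ samples are then independent and uniform in $W$.

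Call samples $k+1,\dots,K$ the *test samples*. We first show that most of them are returned, and then extend this to $W$.

*The test samples.* Fix $j>k$ and let $I=\{1,\dots,k,j\}$. For $i\in I$, let $Z_i$ count the vertices $v$ such that $i$ covers $v$ and $z_i$ is the largest value among the indices in $I$ that cover $v$. Each vertex is counted at most once, so $\sum_{i\in I}Z_i\le n$.

Steps 2 and 3 treat all $K$ indices alike. Hence the $K$ triples $(u_i,v_i,z_i)$ are exchangeable, and all the $Z_i$ have the same expectation. By Markov's inequality,
$$\Pr[Z_j>h/2]\le\frac{2n}{h(k+1)}\le\frac1{16}.$$

Let $B_j$ be the set of arcs of $b_j$ whose heads have score below $z_j$. Every reference $i$ that covers $v_j$ has $z_i<z_j$, by the constraints of Step 3. So $(u_j,v_j)\in B_j$.

The set $B_j$ has at most $h/2$ wrong arcs, by assumption. If $(u_j,v)$ is a right arc of $B_j$, then $j$ covers $v$ and $z_j$ exceeds the value of every reference that covers $v$. So $B_j$ has at most $Z_j$ right arcs. When $Z_j\le h/2$ we get $|B_j|\le h$, and Step 5 returns all of $B_j$.

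Each test sample is thus missed with probability at most $1/16$. By Markov's inequality again, the probability that more than a quarter of them are missed is at most $1/4$.

*From the test samples to $W$.* Condition on the first $k$ samples. The returned set is now a function $R(y)$ of the point $y=(z_1,\dots,z_k)$. This function does not depend on the test samples, and it is constant on the interior of each of the $k!$ simplices of $[0,1]^k$.

Call a point $y$ *bad* if $R(y)$ misses more than half of $W$. Say that $y$ *survives* if $R(y)$ misses at most a quarter of the $4kL$ test samples. By Hoeffding's inequality, each fixed bad point survives with probability at most $e^{-kL/2}$. The expected volume of the surviving bad points is therefore at most $e^{-kL/2}$.

This volume is either zero or at least $1/k!$. Since $k\le33n\le n^2$, we have $k!\le e^{2kL/7}$. So the volume is nonzero with probability at most
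$$k!\,e^{-kL/2}\le e^{-3kL/14}\le\frac18,$$
where we used $k\ge32$. This event concerns all simplices at once, so it does not matter that the point actually drawn depends on the test samples.

The three failure probabilities sum to $1/8+1/4+1/8=1/2$. If no failure occurs, the point drawn survives and is not bad. ∎ (Lemma 4)

**Lemma 5.** *Consider a stage that starts with $m>72nL$ edges. In expectation, it leaves at most $m/2$ edges undecided, commits to at most $t+2$ wrong arcs, and makes $O(nL^3+n^2L^3/t)$ queries.*

*Proof.* Since $72nL<m\le n^2/2$, we have $n\ge33$ and
$$9\le h\le n,\qquad h\ge\frac{m}{9nL},\qquad \frac Dh\le18L.$$
There are at most $n+m/D\le2n$ bundles.

*Undecided edges.* By Lemma 3, Step 2 produces at most $m/(72L^2)$ wrong arcs in expectation. In Step 4, each of them is seen with probability $q$ and then sends at most $D$ arcs to $F'$. Since $qD\le18L^2$, Step 4 contributes at most $m/4$ arcs in expectation. Step 5 contributes at most $L\cdot2n\cdot h\le m/4$.

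*Wrong commitments.* A bundle with more than $h/2$ wrong arcs stays in $A$ after Step 4 with probability at most $(1-q)^{h/2}\le e^{-L/2}\le n^{-7/2}$. The event that any such bundle stays contributes at most $2n\cdot n^{-7/2}\cdot n^2/2\le1$ to the expected number of wrong commitments.

Suppose that no such bundle stays. Deleting arcs preserves this property. Let $w_i$ be the number of wrong arcs in $A$ after $i$ calls to `Sieve`. Put $X_i=w_i$ if $w_i\ge t$, and $X_i=0$ otherwise. The sequence $w_i$ is nonincreasing, so Lemma 4 gives $\mathrm E[X_{i+1}]\le\frac34\mathrm E[X_i]$. Therefore
$$\mathrm E[w_L]\le t+\mathrm E[X_L]\le t+n^2(3/4)^{7\ln n}\le t+1.$$

*Queries.* Step 2 makes $O(nL^3)$ queries, and Step 4 makes $qm\le9nL^2$ in expectation. In `Sieve` we have $K=O(nL/h)$. Its first step makes $O(1+Km/t)=O(1+n^2L^2/t)$ queries, and its second makes at most $KD=O(nL^2)$. There are $L$ calls. ∎ (Lemma 5)

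By Lemma 5, the expected number of edges still undecided after $L$ stages is at most $n^22^{-L}\le1$. The expected number of wrong arcs is thus at most $L(t+2)+1\le4Lt$. Summing the cost of the stages, including the $O(nL)$ queries of Step 1, gives the query bound. Apart from sampling linear extensions on polynomially many elements, every step takes polynomial time. ∎ (Theorem 2)

### 3.3 Putting It All Together

The full algorithm learns a prediction and then corrects it.

> **Algorithm `GenSort`$(d)$**
>
> 1. Let $\sigma=$ `LearnOrient`$(n)$.
> 2. Return the orientation found by `Finish`$(\sigma,d)$.

**Theorem 3.** *On every graph with a hidden acyclic orientation of width at most $d$, Algorithm `GenSort` always outputs that orientation. It runs in expected polynomial time and makes $O(n\log^4 n+nd\log n)$ queries in expectation. In particular, generalized sorting takes $O(n\log^4 n)$ expected comparisons.*

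*Proof.* By Theorem 2, the first step makes $O(n\log^4 n)$ queries and leaves at most $4Ln$ wrong arcs, both in expectation. Apply Theorem 1 conditionally on $\sigma$ and take expectations. A Hamiltonian path makes the width one, and it is the unique topological order of the output. ∎ (Theorem 3)

For $d=1$, ordinary sorting already needs $\Omega(n\log n)$ comparisons. For $2\le d\le n/2$, a standard example shows that $\Omega(nd)$ are needed. Arrange the vertices in layers of size $d$, with the last possibly smaller. Join consecutive layers completely, and direct all edges forward. This orientation is acyclic and is covered by $d$ directed paths, and both properties persist when any one edge is reversed. An algorithm that never errs must therefore query all $d(n-d)$ edges.

## 4 Predicting Directions in the Approximate Model

We now drop all promises on the width and ask what a given accuracy costs. Let $Q(n,w)$ be the least worst-case expected number of queries of an algorithm that makes at most $w$ errors in expectation on every acyclic orientation of every $n$-vertex graph.

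**Theorem 4.** *For $1\le w\le n^2/64$,*
$$\Omega\!\left(n+\frac{n^2}{w}\right)\le Q(n,w)\le O\!\left(n\log^4 n+\frac{n^2\log^5 n}{w}\right).$$

*Proof.* For the upper bound, use Theorem 2 with $t=w/(4L)$ if $w\ge4L$, and query every edge otherwise.

For the first term of the lower bound, take the complete graph with a uniformly random order. Note that $n\ge8$. Suppose that an algorithm makes at most $n/8$ queries in expectation. With probability at least $1/2$, it makes at most $n/4$ queries and leaves at least $n/2$ vertices untouched. Given the answers, those vertices are in uniformly random relative order. The expected number of errors is then at least $\frac14\cdot\frac{n(n-2)}8>\frac{n^2}{64}$, which is too many.

For the second term, let $s=\lceil\sqrt{8w}\rceil\le4\sqrt w$ and $r=\lfloor n/(2s)\rfloor\ge n/(16\sqrt w)$. Take a complete bipartite graph with sides $X=X_1\cup\dots\cup X_r$ and $Y=Y_1\cup\dots\cup Y_r$, where each part has $s$ vertices. Leave any other vertices isolated.

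The *base* orientation directs every edge from $X$ to $Y$. Reversing one block $X_i\times Y_j$ keeps it acyclic, as the order $X\setminus X_i,\ Y_j,\ X_i,\ Y\setminus Y_j$ shows.

Suppose that an algorithm makes at most $r^2/4$ queries in expectation, and run it on the base orientation. Call a block *marked* if the algorithm queries one of its edges or predicts at least half of them reversed. The expected number of marked blocks is at most
$$\frac{r^2}4+\frac{2w}{s^2}\le\frac{r^2}2.$$
So some block is unmarked with probability at least $1/2$. Reverse that block. With probability at least $1/2$ the algorithm behaves as before and errs on at least $s^2/2$ edges. Its expected number of errors is at least $s^2/4>w$, a contradiction. Hence $Q(n,w)\ge r^2/4\ge n^2/(1024w)$. ∎ (Theorem 4)

## 5 Conclusion and Future Work

Forbidding comparisons raises the cost of sorting by at most a polylogarithmic factor. We do not know whether it raises the cost at all, since a factor of $\log^3 n$ separates our bound from the $\Omega(n\log n)$ lower bound. Both of our steps rely on randomness, and we leave the deterministic complexity open. It would also be interesting to know whether the sieve helps when comparisons are noisy or have different prices [5, 6].

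## References

[1] N. Alon, M. Blum, A. Fiat, S. Kannan, M. Naor and R. Ostrovsky. Matching nuts and bolts. *SODA*, 1994.

[2] K. Amin, R. Cummings, L. Dworkin, M. Kearns and A. Roth. Online learning and profit maximization from revealed preferences. arXiv:1407.7294, 2014.

[3] I. Banerjee and D. Richards. Sorting under forbidden comparisons. *SWAT*, 2016.

[4] A. Blumer, A. Ehrenfeucht, D. Haussler and M. Warmuth. Occam's razor. *Information Processing Letters* 24, 1987.

[5] M. Charikar, R. Fagin, V. Guruswami, J. Kleinberg, P. Raghavan and A. Sahai. Query strategies for priced information. *Journal of Computer and System Sciences* 64, 2002.

[6] U. Feige, P. Raghavan, D. Peleg and E. Upfal. Computing with noisy information. *SIAM Journal on Computing* 23, 1994.

[7] M. Fredman. How good is the information theory bound in sorting? *Theoretical Computer Science* 1, 1976.

[8] Z. Huang, S. Kannan and S. Khanna. Algorithms for the generalized sorting problem. *FOCS*, 2011.

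[9] M. Huber. Fast perfect sampling from linear extensions. *Discrete Mathematics* 306, 2006.

[10] S. H.-C. Jiang, W. Wang, Y. Zhang and Y. Zhang. Algorithms for the generalized poset sorting problem. *ICALP*, 2024.

[11] J. Kahn and M. Saks. Balancing poset extensions. *Order* 1, 1984.

[12] D. Kleitman and K. Winston. On the number of graphs without 4-cycles. *Discrete Mathematics* 41, 1982.

[13] W. Kuszmaul and S. Narayanan. Stochastic and worst-case generalized sorting revisited. *FOCS*, 2021.

[14] N. Littlestone. Learning quickly when irrelevant attributes abound: a new linear-threshold algorithm. *Machine Learning* 2, 1988.

[15] P. Lu, X. Ren, E. Sun and Y. Zhang. Generalized sorting with predictions. *SOSA*, 2021.

[16] T. Oki and S. Sakaue. Finite and corruption-robust regret bounds in online inverse linear optimization under M-convex action sets. arXiv:2602.01682, 2026.

[17] R. Seidel. Backwards analysis of randomized geometric algorithms. In *New Trends in Discrete and Computational Geometry*, Springer, 1993.
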